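\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\Vv}{\mathbb{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title{Spectral comparison of compound cocycles and the sharp dimension of two-dimensional Navier--Stokes attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the extensions to exterior powers of the derivative cocycle of the two-dimensional Navier--Stokes equations in vorticity form. By comparing these compound cocycles with a stationary semigroup, we prove that the fractal dimension of the global attractor is at most $1+CG^{2/3}$, where $G$ is the Grashof number. This removes the logarithm from the 1988 estimate of Constantin, Foias and Temam. The bound holds on every compact surface, with free boundary conditions if there is a boundary, and $C=4.1$ is admissible on the square torus. Using a localized quadratic Lyapunov functional, we also show that the order $G^{2/3}$ is attained on every such surface.
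\end{abstract}

\noindent\textbf{Keywords:} Navier--Stokes equations, compound cocycles, dimension estimates, Lyapunov functionals.

\tableofcontents

\section{Introduction}

\subsection{Brief introduction}
The dimension of the global attractor $\cA$ of a dissipative semiflow counts its asymptotic degrees of freedom. Upper bounds usually come from the derivative cocycle $\Xi$ in a Hilbert space $\Hh$ and its extensions $\Xi_m$ to the exterior powers $\Hh^{\wedge m}$, called \emph{compound cocycles}. If $\Xi_m$ is uniformly exponentially stable, then the dimension of $\cA$ is at most $m$. Lower bounds come from equilibria with many unstable directions.

We make these two bounds meet for the equation
\begin{equation}\label{NS}
\partial_t\omega+J(\psi,\omega)=\nu\Delta\omega+g,\qquad \Delta\psi=\omega,
\end{equation}
on a smooth compact connected oriented Riemannian surface $M$. Here $J(\psi,\omega)=\nabla^\perp\psi\cdot\nabla\omega$, the viscosity $\nu$ is positive, and $g$ does not depend on time. If $M$ is closed, then $\omega$, $\psi$ and $g$ have zero mean. Otherwise $\psi=\omega=0$ on $\partial M$.

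Equation \eqref{NS} is the Navier--Stokes system for the velocity $\nabla^\perp\psi$ in three classical settings: a flat torus with zero mean flow, the sphere, and a simply connected plane domain with free boundary conditions. On other surfaces it is the stream function model, which omits the harmonic part of the velocity.

Let $\mu_1$ be the first positive eigenvalue of $-\Delta$. The \emph{Grashof number} is
\[
G=\frac{\|g\|_{-1}}{\nu^2\mu_1},\qquad \|g\|_{-1}=\sup_{\chi}\frac{\langle g,\chi\rangle}{\|\nabla\chi\|_{L^2}},
\]
where $\chi$ ranges over the nonzero admissible stream functions. Thus $\|g\|_{-1}$ is the $L^2$-norm of the solenoidal force whose curl is $g$. Our main result, Corollary \ref{cor:main}, states that for all large $G$
\begin{equation}\label{main}
c\,G^{2/3}\le \sup\dim\cA\le C\,G^{2/3}.
\end{equation}
The supremum is over all forces with Grashof number at most $G$, the constants depend only on $M$, and $\dim$ is either the Hausdorff or the fractal dimension.

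\subsection{Historical perspective: the logarithm in the dimension estimate}
Volume contraction was applied to the Navier--Stokes equations in \cite{BV,CF}. Combined with the Lieb--Thirring inequality, as in \cite{Ruelle,Lieb}, it gives the bound $CG$, see \cite{Temam}. In the periodic case, Constantin, Foias and Temam \cite{CFT} measured volumes in the enstrophy norm and proved that
\begin{equation}\label{CFT}
\dim\cA\le C\,G^{2/3}(1+\ln G)^{1/3}\qquad (G\ge1).
\end{equation}
Doering and Gibbon \cite{DG} simplified the proof. Ilyin \cite{Ilyin} extended the estimate to closed surfaces and to domains with free boundary conditions. In the other direction, Liu \cite{Liu} used Kolmogorov flows to obtain the lower bound $cG^{2/3}$ on the square torus.

The power $G^{2/3}$ corresponds to the number of modes below Kraichnan's dissipation wavenumber \cite{Kraichnan}. The status of the logarithm was less clear. Ohkitani \cite{Ohkitani} related it to the logarithmic correction of the energy spectrum, which suggested that it might be genuine. Bounds of the exact order are known when Ekman friction is added \cite{IMT}. For \eqref{NS} itself, \eqref{CFT} has to our knowledge remained the best upper bound; see the survey \cite{Zelik}.

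More recently, Kostianko, Ilyin, Stone and Zelik \cite{KISZ} replaced Kolmogorov flows by arrays of unstable vortices. They obtained lower bounds in plane domains with no-slip conditions, and in the plane with Ekman friction. We know of no earlier lower bound of order $G^{2/3}$ on a general curved surface.

\subsection{Contribution of the present work}
Our upper bound can be phrased in terms resembling the approach that Anikushin \cite{An} developed for delay equations. There, the generator of $\Xi_m$ is written as a feedback perturbation of the additive compound of a stationary operator. The feedback takes a measurement in one of the $m$ variables, and it is controlled by quadratic constraints posed on $\Hh^{\wedge m}$ itself. A quadratic Lyapunov functional then carries spectral information from the stationary problem to the perturbed one. We use this last idea for the lower bound, but we do not need the frequency theorem, since our functionals can be written down directly.

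For the upper bound, the stationary operator is a multiple of the Laplacian and the measurements are contractions with its eigenfunctions. Each contraction has norm at most one on $\Hh^{\wedge m}$, for every $m$. This is the Pauli principle, and it has no counterpart on the full tensor power. We use it for the low modes and use viscosity for the high modes. The resulting bound on the feedback is independent of $m$. Frequency splittings of this kind are familiar from Rumin's proof of Lieb--Thirring inequalities \cite{Rumin}.

This is where we depart from the proofs of \eqref{CFT}. They estimate $\sup_x\sum_j|v_j(x)|^2$, where the $v_j$ are the velocities of $m$ orthonormal vorticities. That quantity is of order $\ln m$ already for the first $m$ Fourier modes. It does not occur in our argument.

For the lower bound, we take the idea of a vortex array from \cite{KISZ}. Its building block is Vishik's unstable vortex \cite{Vishik}, in the compactly supported form of Albritton, Bru\'e and Colombo \cite{ABC}. What we add is a way of counting the unstable eigenvalues. We construct for one vortex an indefinite Lyapunov functional whose defining inequality is local. Copies of this inequality can be added up, with no estimate of the interaction between vortices, and curvature enters only through a weight close to one.

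\subsection{Structure of the present work}
Section \ref{sec:abstract} contains an abstract comparison theorem on exterior powers. In Section \ref{sec:upper} it is applied to \eqref{NS} and gives the upper bound, Theorem \ref{th:upper}. Section \ref{sec:lower} is devoted to the lower bound, Theorem \ref{th:lower}. In Section \ref{sec:torus} we compute the constant for the square torus and discuss the scope of the results. In Appendix \ref{app} we pass from an inviscid unstable vortex to a viscous one.

\subsection{Some general notations}
We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the inner product of $\Hh$ and of its exterior powers. From Section \ref{sec:upper} on, $\Hh$ is $L^2(M)$, restricted to functions of zero mean if $M$ is closed. Dimensions refer to this norm. The disc of radius $r$ centred at the origin of $\R^2$ is $B_r$. The letters $c$ and $C$ denote positive constants that may change from line to line. They never depend on $\nu$, $g$ or $m$.

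\section{Quadratic constraints for additive compounds on exterior powers}\label{sec:abstract}
Let $\Hh$ be a real separable Hilbert space and let $A$ be a positive self-adjoint operator with compact inverse. Let $e_k$ be an orthonormal basis of eigenvectors of $A$, with eigenvalues $0<\mu_1\le\mu_2\le\cdots$. Put $\Vv=D(A^{1/2})$.

The exterior power $\Hh^{\wedge m}$ carries the inner product
\[
\langle\zeta_1\wedge\dots\wedge\zeta_m,\ \xi_1\wedge\dots\wedge\xi_m\rangle=\det(\langle\zeta_i,\xi_j\rangle)_{i,j=1}^m.
\]
The products $e_{k_1}\wedge\dots\wedge e_{k_m}$ with $k_1<\dots<k_m$ form an orthonormal basis. For $\xi\in\Hh$, the \emph{contraction} $\iota_\xi\colon\Hh^{\wedge m}\to\Hh^{\wedge(m-1)}$ is the adjoint of $\Phi\mapsto\xi\wedge\Phi$.

The \emph{additive compound} of an operator $T\colon\Vv\to\Hh$ acts on a product of vectors from $\Vv$ by applying $T$ to each factor in turn and summing. Equivalently,
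\[
T^{[\wedge m]}\Phi=\sum_k Te_k\wedge\iota_{e_k}\Phi.
\]
We view this as a feedback with measurements $\iota_{e_k}\Phi$. They obey the following constraints.

\begin{lemma}\label{lem:pauli}
Let $\Phi\in\Hh^{\wedge m}$ be a unit vector and put $n_k=\|\iota_{e_k}\Phi\|^2$. Then
\[
0\le n_k\le1,\qquad \sum_k\mu_kn_k\ge\mu_1+\dots+\mu_m,\qquad \|\iota_\xi\Phi\|\le\|\xi\|\quad\text{for all }\xi\in\Hh.
\]
\end{lemma}
\begin{proof}
Expand $\Phi$ in the basis above. Then $n_k$ is the sum of the squares of those coefficients whose multi-index contains $k$, so $n_k\le1$. The sum $\sum_k\mu_kn_k$ is a weighted mean of the numbers $\mu_{k_1}+\dots+\mu_{k_m}$, which gives the second inequality. The third is the first one, applied to an orthonormal basis that contains $\xi/\|\xi\|$.
\end{proof}

For $\nu>0$ and a bounded operator $T\colon\Vv\to\Hh$, define
\begin{equation}\label{Gamma}
\Gamma(T)=\sum_k\min\Big\{\|Te_k\|,\ \frac{\|Te_k\|^2}{2\nu\mu_k}\Big\}.
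\end{equation}
The next theorem compares a perturbed equation with the semigroup generated by $-\frac\nu2A^{[\wedge m]}$, whose growth bound is $-\frac\nu2(\mu_1+\dots+\mu_m)$.

\begin{theorem}\label{th:comparison}
Let $\zeta_1,\dots,\zeta_m\in L^2(0,t_0;\Vv)\cap H^1(0,t_0;\Vv^*)$ solve
\[
\dot\zeta=-\nu A\zeta+S(t)\zeta+T(t)\zeta.
\]
Suppose that for almost all $t$ the operators $S(t)\colon\Vv\to\Vv^*$ and $T(t)\colon\Vv\to\Hh$ are bounded, and that $\langle S(t)\zeta,\zeta\rangle=0$ on $\Vv$. Then $\Phi=\zeta_1\wedge\dots\wedge\zeta_m$ satisfies, almost everywhere,
\begin{equation}\label{comparison}
\frac12\frac{d}{dt}\|\Phi\|^2\le\Big(-\frac\nu2\sum_{j=1}^m\mu_j+\Gamma(T(t))\Big)\|\Phi\|^2.
\end{equation}
\end{theorem}
\begin{proof}
The Gram determinant $\|\Phi\|^2$ is absolutely continuous, and its derivative vanishes almost everywhere on its zero set. At almost every other time, let $\theta_1,\dots,\theta_m\in\Vv$ be an orthonormal basis of the span of the $\zeta_j$. Differentiating the determinant gives Liouville's formula
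\[
\frac{1}{2\|\Phi\|^2}\frac{d}{dt}\|\Phi\|^2=-\nu\sum_j\|A^{1/2}\theta_j\|^2+\sum_j\langle T\theta_j,\theta_j\rangle.
\]
Put $\Theta=\theta_1\wedge\dots\wedge\theta_m$ and $n_k=\|\iota_{e_k}\Theta\|^2$. For $\xi,\xi'\in\Hh$ we have
\[
\langle\iota_\xi\Theta,\iota_{\xi'}\Theta\rangle=\sum_j\langle\theta_j,\xi\rangle\langle\theta_j,\xi'\rangle.
\]
In particular $\sum_j\|A^{1/2}\theta_j\|^2=\sum_k\mu_kn_k$. The expansion of each $\theta_j$ in the basis $e_k$ converges in $\Vv$. Hence, by Lemma \ref{lem:pauli},
\[
\sum_j\langle T\theta_j,\theta_j\rangle=\sum_k\langle\iota_{e_k}\Theta,\iota_{Te_k}\Theta\rangle\le\sum_k\|Te_k\|\,n_k^{1/2}.
\]
Since $n_k\le1$,
\[
\|Te_k\|\,n_k^{1/2}-\frac\nu2\mu_kn_k\le\min\Big\{\|Te_k\|,\ \frac{\|Te_k\|^2}{2\nu\mu_k}\Big\}.
\]
Sum over $k$. The remaining half of the viscous term is at most $-\frac\nu2\sum_{j\le m}\mu_j$ by Lemma \ref{lem:pauli}.
\end{proof}

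\begin{remark}
On the full tensor power, the analogue of $n_k$ for the vector $e_k\otimes\dots\otimes e_k$ equals $m$. It is antisymmetry that makes the first entry of the minimum in \eqref{Gamma} available.
\end{remark}

\section{Compound cocycles generated by the vorticity equation}\label{sec:upper}

\subsection{Infinitesimal description of the cocycle}
Let $A=-\Delta$ in $\Hh$, with Dirichlet conditions if $\partial M\ne\emptyset$, and let $g\in\Vv^*$. We use the following standard facts, see \cite{BV,Ilyin,Temam}. Equation \eqref{NS} generates a semiflow $\pi$ in $\Hh$ with a compact global attractor $\cA$. The maps $\pi^t$ are smooth. The derivative $\Xi^t(\omega_0)=D\pi^t(\omega_0)$ is the solution operator of
\begin{equation}\label{lin}
\partial_t\zeta=\nu\Delta\zeta-J(\psi,\zeta)-J(\Delta^{-1}\zeta,\omega),\qquad\omega(t)=\pi^t(\omega_0).
\end{equation}
It is compact for $t>0$. The solutions of \eqref{NS} and \eqref{lin} belong to the class used in Theorem \ref{th:comparison}.

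Equation \eqref{lin} has the form required in that theorem, with
\begin{equation}\label{T}
S\zeta=-J(\psi,\zeta),\qquad T\zeta=T_\omega\zeta=-J(\Delta^{-1}\zeta,\omega).
\end{equation}
For $\omega\in\Vv$ the operator $T_\omega\colon\Vv\to\Hh$ is bounded, because $\nabla\Delta^{-1}$ maps $\Vv$ into $H^2\subset L^\infty$.

Let $\Xi^t_m(\omega_0)$ be the operator induced by $\Xi^t(\omega_0)$ on $\Hh^{\wedge m}$. Its norm is the product of the $m$ largest singular values of $\Xi^t(\omega_0)$, and it is attained on a product of $m$ vectors. The largest uniform Lyapunov exponent of $\Xi_m$ is
\[
\lambda_1(\Xi_m)=\lim_{t\to\infty}\frac1t\ln\sup_{\omega_0\in\cA}\|\Xi^t_m(\omega_0)\|.
\]
By a theorem of Chepyzhov and Ilyin \cite{CI}, a compact strictly invariant set of a $C^1$ map in a Hilbert space has fractal dimension at most $m$ if the derivative uniformly contracts $m$-volumes on it. Applied to $\pi^t$ with large $t$, it gives
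\begin{equation}\label{CI}
\lambda_1(\Xi_m)<0\quad\Longrightarrow\quad\dim_F\cA\le m.
\end{equation}

We measure the enstrophy dissipation on the attractor by the dimensionless number
\[
\cK=\frac1{\nu\mu_1}\limsup_{t\to\infty}\ \sup_{\omega_0\in\cA}\Big(\frac1t\int_0^t\|\nabla\omega(s)\|^2ds\Big)^{1/2}.
\]
If $\nu\mu_1(\nu\mu_1\cK)^2$ is taken as the dissipation rate per unit area, then $\mu_1\cK^{2/3}$ is the square of Kraichnan's wavenumber. Multiplying \eqref{NS} by $\omega$ gives
\begin{equation}\label{enstrophy}
\frac{d}{dt}\|\omega\|^2+\nu\|\nabla\omega\|^2\le\frac{\|g\|_{-1}^2}{\nu}=\nu^3\mu_1^2G^2.
\end{equation}
Since $\cA$ is bounded, it follows that $\cK\le G$.

\subsection{Estimates for the feedback}
We need only the crudest form of the local Weyl law.

\begin{lemma}\label{lem:weyl}
There is $C=C(M)$ such that for all $\Lambda>0$ and $x\in M$
\[
\#\{k:\mu_k\le\Lambda\}\le C\Lambda,\qquad\sum_{\mu_k\le\Lambda}|\nabla e_k(x)|^2\le C\Lambda^2.
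\]
\end{lemma}
\begin{proof}
We may assume that $\Lambda\ge\mu_1$. Let $\phi$ lie in the span of the $e_k$ with $\mu_k\le\Lambda$. Elliptic regularity gives $\|\phi\|_{H^s}\le C\Lambda^{s/2}\|\phi\|$ for $s=1,2,3$. Apply Agmon's inequality $\|h\|_\infty^2\le C\|h\|_{L^2}\|h\|_{H^2}$ to $\phi$ and to $\nabla\phi$. This yields
\[
|\phi(x)|^2\le C\Lambda\|\phi\|^2,\qquad|\nabla\phi(x)|^2\le C\Lambda^2\|\phi\|^2.
\]
Maximize over $\|\phi\|=1$, treating the two components of $\nabla\phi(x)$ separately. We obtain the second claim and the bound $\sum_{\mu_k\le\Lambda}e_k(x)^2\le C\Lambda$. Integrating the latter over $M$ gives the first claim.
\end{proof}

\begin{proposition}\label{prop:Gamma}
There is $c_0=c_0(M)$ such that for all $\omega\in\Vv$
\[
\Gamma(T_\omega)\le c_0\,\nu\mu_1\Big(\frac{\|\nabla\omega\|}{\nu\mu_1}\Big)^{4/3}.
\]
\end{proposition}
\begin{proof}
Let $D=\|\nabla\omega\|>0$ and $\Lambda>0$. For $j\in\mathbb Z$ put
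\[
\Lambda_j=2^j\Lambda,\qquad I_j=\{k:\Lambda_j/2<\mu_k\le\Lambda_j\}.
\]
We have $T_\omega e_k=\mu_k^{-1}J(e_k,\omega)$. By Lemma \ref{lem:weyl}, $\#I_j\le C\Lambda_j$ and
\[
\sum_{k\in I_j}\|T_\omega e_k\|^2\le\frac4{\Lambda_j^2}\int_M\sum_{k\in I_j}|\nabla e_k|^2\,|\nabla\omega|^2\le CD^2.
\]
For $j\le0$ use the first entry of the minimum in \eqref{Gamma} and the Cauchy--Schwarz inequality. For $j\ge1$ use the second entry. Then
\[
\Gamma(T_\omega)\le C\sum_{j\le0}D\Lambda_j^{1/2}+C\sum_{j\ge1}\frac{D^2}{\nu\Lambda_j}\le C\Big(D\Lambda^{1/2}+\frac{D^2}{\nu\Lambda}\Big).
\]
The choice $\Lambda=(D/\nu)^{2/3}$ gives $\Gamma(T_\omega)\le C\nu^{-1/3}D^{4/3}$. This is the claim, since $\mu_1$ depends only on $M$.
\end{proof}

\subsection{Spectral comparison and the upper bound}

\begin{theorem}\label{th:upper}
For all $\nu>0$, $g\in\Vv^*$ and $m\ge1$,
\begin{equation}\label{lambda}
\lambda_1(\Xi_m)\le-\frac\nu2\sum_{j=1}^m\mu_j+c_0\nu\mu_1\cK^{4/3}.
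\end{equation}
Consequently, with $C=C(M)$,
\[
\dim_F\cA\le1+C\cK^{2/3}\le1+CG^{2/3}.
\]
\end{theorem}
\begin{proof}
Theorem \ref{th:comparison}, Proposition \ref{prop:Gamma} and Gronwall's lemma give
\[
\frac1t\ln\|\Xi_m^t(\omega_0)\|\le-\frac\nu2\sum_{j=1}^m\mu_j+c_0\nu\mu_1\,\frac1t\int_0^t\Big(\frac{\|\nabla\omega(s)\|}{\nu\mu_1}\Big)^{4/3}ds.
\]
H\"older's inequality in $s$ yields \eqref{lambda}. By Lemma \ref{lem:weyl} we have $\mu_j\ge cj\mu_1$. So the right-hand side of \eqref{lambda} is negative for every integer $m>C\cK^{2/3}$. Apply \eqref{CI} to the smallest such integer.
\end{proof}

\begin{remark}
The estimate can be expressed through an explicit Lyapunov functional on $\cA\times\Hh^{\wedge m}$. For $G>0$ put
\[
V(\omega,\Phi)=\exp\Big(\frac{4c_0\|\omega\|^2}{3\nu^2\mu_1G^{2/3}}\Big)\|\Phi\|^2.
\]
Combine \eqref{comparison} and \eqref{enstrophy} with Young's inequality $X^{4/3}\le\frac23G^{-2/3}X^2+\frac13G^{4/3}$. Along products of solutions of \eqref{lin}, this gives
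\[
\dot V\le\Big(2c_0\nu\mu_1G^{4/3}-\nu\sum_{j\le m}\mu_j\Big)V.
\]
\end{remark}

\section{Quadratic Lyapunov functionals for arrays of vortices}\label{sec:lower}
In this section we work with stream functions and write $(\phi,\chi)=\int\nabla\phi\cdot\nabla\chi$. Consider an equilibrium with stream function $\nu\Psi$, where $\Psi$ is smooth and compactly supported in the interior. Put $\zeta=\Delta\phi$ in \eqref{lin} and test with a stream function $\chi$. Using $\int J(h_1,h_2)h_3=\int J(h_3,h_1)h_2$, we get
\begin{equation}\label{weak}
(\partial_t\phi,\chi)=\nu\,a(\phi,\chi),\qquad a(\phi,\chi)=\int\big[-\Delta\phi\,\Delta\chi+J(\chi,\Psi)\Delta\phi+J(\chi,\phi)\Delta\Psi\big].
\end{equation}
In coordinates where the metric is $e^{2\sigma}|dy|^2$, the form $(\cdot,\cdot)$ has its Euclidean expression. The form $a$ has its Euclidean expression with the integrand multiplied by $e^{-2\sigma}$.

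\subsection{A Lyapunov functional for one vortex}
Let $\cH$ be the space of functions on $\R^2$ with gradient in $L^2$, modulo constants, with the inner product $(\cdot,\cdot)$. Let $\cV=\{\phi\in\cH:\Delta\phi\in L^2\}$. The map $\nabla^\perp$ identifies $\cH$ and $\cV$ with the solenoidal fields in $L^2$ and $H^1$. The space $C_c^\infty(\R^2)$ is dense in both.

Given $\Psi\in C_c^\infty(\R^2)$, the form $a$ is bounded on $\cV\times\cV$, and $-a$ is coercive after adding a multiple of $(\cdot,\cdot)$. So $(\cL\phi,\chi)=a(\phi,\chi)$ defines the generator $\cL$ of an analytic semigroup in $\cH$. By Rellich's theorem, $\cL$ is a relatively compact perturbation of $\Delta$. Hence, for each $\kappa>0$, its spectrum in $\{\re\lambda\ge\kappa\}$ consists of finitely many eigenvalues of finite multiplicity.

\begin{lemma}\label{lem:vortex}
There is $\Psi\in C_c^\infty(\R^2)$ for which $\cL$ has an eigenvalue with positive real part.
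\end{lemma}

The proof is in Appendix \ref{app}. Fix such a $\Psi$. Fix also $\kappa>0$ such that the line $\re\lambda=\kappa$ misses the spectrum of $\cL$ and some eigenvalue lies to its right. Put
\[
a_\kappa(\phi,\chi)=a(\phi,\chi)-\kappa(\phi,\chi),\qquad E(\phi;U)=\int_U\big(|\Delta\phi|^2+\kappa|\nabla\phi|^2\big).
\]
We take $E(\phi)=E(\phi;\R^2)$ as the squared norm of $\cV$.

\begin{proposition}\label{prop:F}
There is a finite-rank operator $F\phi=\sum_is_i(\phi,\eta_i)\eta_i$, with $s_i=\pm1$ and $\eta_i\in C_c^\infty(\R^2)$, such that
\begin{equation}\label{lyap}
a_\kappa(\phi,F\phi-\phi)\ge\tfrac14E(\phi)\qquad\text{for all }\phi\in\cV.
\end{equation}
Moreover, the quadratic form $Q(\phi)=(F\phi-\phi,\phi)$ is positive at some $\phi_*\in C_c^\infty(\R^2)$.
\end{proposition}
\begin{proof}
Let $B$ be a disc containing the support of $\Psi$. By \eqref{weak} and Young's inequality,
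\[
-a_\kappa(\phi,\phi)=E(\phi)-\int J(\phi,\Psi)\Delta\phi\ge\tfrac34E(\phi)-C_1\int_B|\nabla\phi|^2.
\]
We claim that there are finitely many $\xi_l\in C_c^\infty$ with
\[
C_1\int_B|\nabla\phi|^2\le\tfrac14E(\phi)+\sum_l(\phi,\xi_l)^2\qquad\text{for all }\phi\in\cV.
\]
If not, take a sequence $\xi_l'\in C_c^\infty$ that is dense in $\cH$. There are then $\phi_n$ with $E(\phi_n)=1$ and
\[
C_1\int_B|\nabla\phi_n|^2>\tfrac14+n\sum_{l\le n}(\phi_n,\xi_l')^2.
\]
The left-hand side is bounded, so $\phi_n\to0$ weakly in $\cV$. By Rellich's theorem the left-hand side tends to zero, a contradiction. This proves the claim, and therefore
\begin{equation}\label{garding}
-a_\kappa(\phi,\phi)\ge\tfrac12E(\phi)-\sum_l(\phi,\xi_l)^2.
\end{equation}

Let $\Pi$ be the spectral projector of the adjoint $\cL^*$ for the half-plane $\re\lambda>\kappa$. It is real and has finite rank. For $t\ge0$ define
\[
\xi_l^+(t)=e^{-t(\cL^*-\kappa)}\Pi\xi_l,\qquad\xi_l^-(t)=e^{t(\cL^*-\kappa)}(I-\Pi)\xi_l.
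\]
Integration by parts shows that $\xi_l\in D(\cL^*)$. So both functions are continuous and decay exponentially in the graph norm of $\cL^*$, and hence in $\cV$. For $\phi\in\cV$ they satisfy
\[
a_\kappa(\phi,\xi_l^\pm)=\mp\frac{d}{dt}(\phi,\xi_l^\pm).
\]
Consequently, the operator
\[
F_0\phi=4\sum_l\int_0^\infty\big[(\phi,\xi_l^+)\xi_l^+-(\phi,\xi_l^-)\xi_l^-\big]dt
\]
satisfies
\[
a_\kappa(\phi,F_0\phi)=2\sum_l\big[(\phi,\Pi\xi_l)^2+(\phi,(I-\Pi)\xi_l)^2\big]\ge\sum_l(\phi,\xi_l)^2.
\]
Together with \eqref{garding}, this gives $a_\kappa(\phi,F_0\phi-\phi)\ge\frac12E(\phi)$.

Truncate the integrals, replace them by Riemann sums, and approximate the finitely many resulting vectors in $\cV$ by elements of $C_c^\infty$. We obtain an operator $F$ of the required form, arbitrarily close to $F_0$ in the norm of operators from $\cH$ to $\cV$. Since $a_\kappa$ is bounded on $\cV\times\cV$, inequality \eqref{lyap} follows.

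Finally, an eigenvalue with $\re\lambda>\kappa$ gives a nonzero real solution $\phi(t)$ of $\dot\phi=\cL\phi$ such that $e^{-\kappa t}\phi(t)\to0$ as $t\to-\infty$. As $F$ is symmetric,
\[
\frac{d}{dt}\big(e^{-2\kappa t}Q(\phi)\big)=2e^{-2\kappa t}a_\kappa(\phi,F\phi-\phi)>0.
\]
Thus $Q(\phi(0))>0$. The density of $C_c^\infty$ in $\cH$ provides $\phi_*$.
\end{proof}

\subsection{Localization of the Lyapunov inequality}
Choose $\rho\ge1$ so that $\Psi$, $\phi_*$ and all $\eta_i$ are supported in $B_\rho$. Then $F\phi$ depends only on $\nabla\phi$ in $B_\rho$. For $R>\rho$, a weight $w\in L^\infty(B_R)$ and $\phi\in H^2(B_R)$, put $\chi=F\phi-\phi$ and
\[
\cD_w(\phi)=\int_{B_R}\Big\{w\big[-\Delta\phi\,\Delta\chi+J(\chi,\Psi)\Delta\phi+J(\chi,\phi)\Delta\Psi\big]-\kappa\nabla\phi\cdot\nabla\chi\Big\}dx.
\]
No boundary conditions are imposed on $\phi$ in the next lemma. This is what allows us to add up its copies.

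\begin{lemma}\label{lem:local}
There are $R>\rho$ and $\delta>0$ such that $\cD_w(\phi)\ge0$ for all $\phi\in H^2(B_R)$ and all $w$ with $|w-1|\le\delta$.
\end{lemma}
\begin{proof}
We have $\cD_1(\phi)=E(\phi;B_R)+q(\phi)$, where
\[
q(\phi)=a_\kappa(\phi,F\phi)-\int J(\phi,\Psi)\Delta\phi.
\]
The form $q$ depends only on the restriction of $\phi$ to $B_\rho$, modulo constants. Inequality \eqref{lyap} says that $q\ge-\frac34E$ on $\cV$.

Let $R=2^n\rho$ and $\phi\in H^2(B_R)$. Among the $n$ annuli $U=B_{2r}\setminus B_r$ with $r=2^j\rho$ and $0\le j<n$, choose one with $E(\phi;U)\le E(\phi;B_R)/n$. Let $\bar\phi$ be the mean of $\phi$ over $U$. Fix $\theta\in C_c^\infty(B_2)$ equal to one on $B_1$, and put
\[
\tilde\phi(x)=\theta(x/r)\,(\phi(x)-\bar\phi).
\]
Poincar\'e's inequality gives $\|\phi-\bar\phi\|_{L^2(U)}\le Cr\|\nabla\phi\|_{L^2(U)}$. Since $r\ge1$, it follows that
\[
E(\tilde\phi)\le E(\phi;B_r)+CE(\phi;U)\le(1+C/n)E(\phi;B_R),
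\]
with $C$ independent of $n$. Also $q(\phi)=q(\tilde\phi)\ge-\frac34E(\tilde\phi)$. For a fixed large $n$ we conclude that $\cD_1(\phi)\ge\frac18E(\phi;B_R)$.

Finally, $E(\chi;B_R)\le CE(\phi;B_R)$. Hence $|\cD_w(\phi)-\cD_1(\phi)|\le C\delta E(\phi;B_R)$, and it suffices to take $\delta$ small.
\end{proof}

\subsection{Counting unstable eigenvalues and the lower bound}

\begin{theorem}\label{th:lower}
There are positive $c$ and $G_0$, depending only on $M$, with the following property. For all $\nu>0$ and $G\ge G_0$ there is a smooth $g$, with Grashof number at most $G$, for which \eqref{NS} has an equilibrium with at least $cG^{2/3}$ eigenvalues in the half-plane
\[
\re\lambda\ge c\,\nu\mu_1G^{2/3}.
\]
Eigenvalues are counted with algebraic multiplicity.
\end{theorem}
\begin{proof}
Take isothermal coordinates $y$ near an interior point of $M$, with metric $e^{2\sigma}|dy|^2$ and $\sigma(0)=0$. Fix a closed coordinate square on which $|e^{-2\sigma}-1|\le\delta$. For small $\varepsilon>0$ it contains $N\ge c\varepsilon^{-2}$ disjoint discs of radius $\varepsilon R$. Let $y_1,\dots,y_N$ be their centres. On the $i$th disc we use the variable $x=(y-y_i)/\varepsilon\in B_R$. Put
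\[
\Psi_\varepsilon=\sum_{i=1}^N\Psi\Big(\frac{y-y_i}\varepsilon\Big),\qquad g=\nu^2\big(J(\Psi_\varepsilon,\Delta\Psi_\varepsilon)-\Delta^2\Psi_\varepsilon\big),
\]
where $J$ and $\Delta$ are those of $M$. On a closed surface, stream functions are understood modulo constants. Then $\nu\Delta\Psi_\varepsilon$ is an equilibrium of \eqref{NS}. Derivatives of $\Psi_\varepsilon$ of order $s$ are bounded by $C\varepsilon^{-s}$, so
\begin{equation}\label{force}
\|g\|_{-1}\le\nu^2\big(\|\nabla\Psi_\varepsilon\|_\infty\|\Delta\Psi_\varepsilon\|+\|\nabla\Delta\Psi_\varepsilon\|\big)\le C_2\nu^2\mu_1\varepsilon^{-3}.
\end{equation}

For a stream function $\phi$ on $M$, let $\phi_i(x)=\phi(y_i+\varepsilon x)$. Let $F_\varepsilon\phi$ be equal to $(F\phi_i)(x)$ on the $i$th disc and to zero outside the discs. The Dirichlet integral is conformally invariant. Therefore $F_\varepsilon$ is symmetric with respect to $(\cdot,\cdot)$ on $M$. Define
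\[
Q_\varepsilon(\phi)=(F_\varepsilon\phi-\phi,\phi).
\]
Through $\phi=\Delta^{-1}\zeta$, this is a bounded quadratic form on $\Hh$. The $N$ copies of $\phi_*$ lie in different discs, so $Q_\varepsilon$ is positive definite on their span.

Let $a_M$ be the form \eqref{weak} on $M$ associated with $\Psi_\varepsilon$. Put $\chi=F_\varepsilon\phi-\phi$ and $w_i(x)=e^{-2\sigma(y_i+\varepsilon x)}$. Let $M'$ be the complement of the discs. On $M'$ we have $\Psi_\varepsilon=0$ and $\chi=-\phi$. Changing variables in each disc, we get
\[
a_M(\phi,\chi)-\frac{\kappa}{\varepsilon^2}(\phi,\chi)=\frac1{\varepsilon^2}\sum_{i=1}^N\cD_{w_i}(\phi_i)+\int_{M'}\Big(|\Delta\phi|^2+\frac\kappa{\varepsilon^2}|\nabla\phi|^2\Big).
\]
By Lemma \ref{lem:local}, this is nonnegative. Hence, with $\gamma=\nu\kappa\varepsilon^{-2}$, the function $e^{-2\gamma t}Q_\varepsilon(\phi(t))$ is nondecreasing along every solution of the linearized equation.

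The linearized operator generates an analytic semigroup in $\Hh$ and has compact resolvent. Write $\Hh=\Hh_+\oplus\Hh_-$, where $\Hh_+$ is the finite-dimensional spectral subspace for $\re\lambda\ge\gamma$ and $\Hh_-$ is the complementary spectral subspace. For initial data in $\Hh_-$, the function $e^{-2\gamma t}Q_\varepsilon(\phi(t))$ tends to zero as $t\to+\infty$. So $Q_\varepsilon\le0$ on $\Hh_-$. Thus $\Hh_-$ meets our $N$-dimensional positive subspace only at zero, and $\dim\Hh_+\ge N$.

It remains to take $\varepsilon=(C_2/G)^{1/3}$ and use \eqref{force}.
\end{proof}

Let $\Sigma=\max\{0,\sup_m\lambda_1(\Xi_m)\}$ be the largest growth rate of infinitesimal volumes over $\cA$.

\begin{corollary}\label{cor:main}
There are positive $c$, $C$ and $G_0$, depending only on $M$, such that for all $\nu>0$ and $G\ge G_0$
\[
cG^{2/3}\le\sup_g\dim_H\cA\le\sup_g\dim_F\cA\le CG^{2/3}
\]
and
\[
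c\,\nu\mu_1G^{4/3}\le\sup_g\Sigma\le C\nu\mu_1G^{4/3}.
\]
The suprema are taken over all $g$ with Grashof number at most $G$.
\end{corollary}
\begin{proof}
The upper bounds follow from Theorem \ref{th:upper}. For the lower bounds, take the equilibrium from Theorem \ref{th:lower}. Its local unstable manifold is contained in $\cA$, and the dimension of this manifold is the number of eigenvalues with positive real part \cite{BV,Temam}. This gives the bound on $\dim_H\cA$. Moreover, $\lambda_1(\Xi_m)$ is at least the sum of the real parts of the $m$ leading eigenvalues at the equilibrium. Taking $m=\lceil cG^{2/3}\rceil$ gives the bound on $\Sigma$.
\end{proof}

\section{Computation of constants and further discussion}\label{sec:torus}
On the torus, the quantity \eqref{Gamma} can be estimated directly.

\begin{theorem}
Let $M=(\R/2\pi\mathbb Z)^2$, so that $\mu_1=1$. Then for all $\nu$ and $g$
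\[
\dim_F\cA\le1+4.1\,\cK^{2/3}\le1+4.1\,G^{2/3}.
\]
\end{theorem}
\begin{proof}
Put $W=\|\nabla\omega\|/(2\sqrt2\,\pi)$. The nonzero points of $\mathbb Z^2$ split into quadruples $\{\pm k,\pm k^\perp\}$. To each quadruple correspond four orthonormal eigenfunctions: the sines and cosines of $k\cdot x$ and $k^\perp\cdot x$, divided by $\sqrt2\,\pi$. The sum of $\|T_\omega e\|^2$ over these four functions equals
\[
\frac{\|k^\perp\cdot\nabla\omega\|^2+\|k\cdot\nabla\omega\|^2}{2\pi^2|k|^4}=\frac{4W^2}{|k|^2}.
\]
The function $s\mapsto\min\{\sqrt s,\ s/(2\nu|k|^2)\}$ is concave. Therefore
\[
\Gamma(T_\omega)\le\sum_{k\ne0}\min\Big\{\frac W{|k|},\ \frac{W^2}{2\nu|k|^4}\Big\}.
\]
There are $8j$ lattice points with $\max\{|k_1|,|k_2|\}=j$, and they satisfy $|k|\ge j$. With $r=(W/2\nu)^{1/3}$ we obtain
\[
\Gamma(T_\omega)\le8W\sum_{j\ge1}\min\{1,(r/j)^3\}\le8W\int_0^\infty\min\{1,(r/s)^3\}\,ds=12Wr.
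\]
So Proposition \ref{prop:Gamma} holds with $c_0=3\cdot2^{-1/3}\pi^{-4/3}<0.52$.

For $s\ge1$, the number of lattice points with $0<|k|\le s$ is at most $4\lfloor s\rfloor(\lfloor s\rfloor+1)\le8s^2$. Hence $\mu_j\ge j/8$, and \eqref{lambda} gives
\[
\lambda_1(\Xi_m)\le\nu\Big(0.52\,\cK^{4/3}-\frac{m^2}{32}\Big).
\]
Since $32\cdot0.52<4.1^2$, this is negative for $m>4.1\,\cK^{2/3}$. Now apply \eqref{CI}.
\end{proof}

We have not tried to optimize this constant.

Two questions are not settled by our results. First, the forces in Theorem \ref{th:lower} oscillate on a scale that shrinks as $G$ grows, as do those in \cite{Liu}. We do not determine the growth of $\dim\cA$ for one fixed force as $\nu\to0$. Second, the upper bound relies on \eqref{enstrophy}, which is not available under no-slip boundary conditions.

\appendix
\section{Unstable viscous vortices}\label{app}
Here we prove Lemma \ref{lem:vortex}. The argument is a compact perturbation argument of the type used in \cite{Vishik,ABC}.

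For an integer $\ell\ge2$, let $L^2_\ell$ be the complex space of functions in $L^2(\R^2)$ that are invariant under the rotation by $2\pi/\ell$. Each $\zeta\in L^2_\ell$ has a unique velocity $v[\zeta]$ that is equivariant under this rotation and satisfies
\[
\nabla v\in L^2,\qquad\operatorname{div}v=0,\qquad\operatorname{curl}v=\zeta.
\]
We have $\|\nabla v[\zeta]\|_{L^2}=\|\zeta\|_{L^2}$. By symmetry, $v[\zeta]$ has zero mean over every disc $B_r$.

We use the following result of Vishik \cite{Vishik}, in the form given in \cite[Theorem 2.1 and Proposition 2.2]{ABC}.

\begin{theorem}\label{th:vishik}
There are $\ell\ge2$ and a radial function $\Psi_0\in C_c^\infty(\R^2)$ such that the linearized Euler operator
\[
\zeta\mapsto-\nabla^\perp\Psi_0\cdot\nabla\zeta-v[\zeta]\cdot\nabla\Delta\Psi_0
\]
has an eigenvalue $\lambda_0$ with $\re\lambda_0>0$ in $L^2_\ell$.
\end{theorem}

In \cite{ABC} it is the azimuthal velocity field that has compact support. Its stream function is then constant near infinity, and we subtract this constant.

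\begin{proof}[Proof of Lemma \ref{lem:vortex}]
Put $u_0=\nabla^\perp\Psi_0$, $\Omega_0=\Delta\Psi_0$ and $K\zeta=-v[\zeta]\cdot\nabla\Omega_0$. By the Poincar\'e inequality and Rellich's theorem, $K$ is compact in $L^2_\ell$.

For $\alpha\ge0$, the operator $N_\alpha=\alpha\Delta-u_0\cdot\nabla$ generates a contraction semigroup in $L^2_\ell$. So $R_\alpha(\lambda)=(\lambda-N_\alpha)^{-1}$ has norm at most $1/\re\lambda$ when $\re\lambda>0$. The smooth compactly supported functions in $L^2_\ell$ form a core for $N_0$, and for such functions
\[
R_\alpha(\lambda)(\lambda-N_0)\zeta-\zeta=\alpha R_\alpha(\lambda)\Delta\zeta.
\]
Hence $R_\alpha(\lambda)\to R_0(\lambda)$ strongly as $\alpha\to0$. Since $K$ is compact, the holomorphic families
\[
Z_\alpha(\lambda)=I-R_\alpha(\lambda)K
\]
converge to $Z_0(\lambda)$ in norm. By equicontinuity, the convergence is locally uniform in $\re\lambda>0$.

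The operator $Z_0(\lambda)$ is invertible for large $\re\lambda$ and is not invertible at $\lambda_0$. By the analytic Fredholm theorem, it is invertible on the boundary of a small closed disc about $\lambda_0$ in the right half-plane. Suppose that $Z_\alpha$ were invertible throughout this disc for a sequence $\alpha\to0$. The inverses would be uniformly bounded on the boundary, and by the maximum principle also at $\lambda_0$. Then $Z_0(\lambda_0)$ would be invertible, which is false.

Thus, for some $\alpha>0$ and some $\lambda$ with $\re\lambda>0$, the operator $Z_\alpha(\lambda)$ has a nonzero kernel. An element $\zeta\ne0$ of the kernel lies in $H^2\cap L^2_\ell$ and satisfies
\[
(\lambda-\alpha\Delta)\zeta=-\operatorname{div}\big(u_0\zeta+v[\zeta]\,\Omega_0\big).
\]
The field in parentheses is in $L^2$. So $\zeta$ is the divergence of an $L^2$ field, and $\zeta=\Delta\phi$ for a unique $\phi$ in the complexification of $\cV$. By uniqueness, $\nabla^\perp\phi$ is equivariant, and therefore $\nabla^\perp\phi=v[\zeta]$.

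Divide the equation by $\alpha$ and test it with $\chi\in C_c^\infty$. We obtain $(\lambda/\alpha)(\phi,\chi)=a(\phi,\chi)$, where $a$ is associated with $\Psi=\Psi_0/\alpha$. By density this holds for all $\chi\in\cV$. So $\lambda/\alpha$ is an eigenvalue of $\cL$.
\end{proof}

\end{document}
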